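\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\mathbf e}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\title[Permutation groups of generalized Markoff graphs]
{The Permutation Groups of Generalized Markoff Graphs Modulo Every Prime}
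\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge5$ be a prime and let $D\in\F_p\setminus\{4\}$.
The Vieta involutions of $x^2+y^2+z^2-xyz=D$ permute the trace triples
of generating pairs of $\SL_2(\F_p)$ and commute with the even sign
changes. We determine the permutation group that they generate, for
all $p$ and $D$. It contains the commutator subgroup of the
centralizer of the sign changes. In particular it is transitive, and
it acts on sign classes as the alternating or symmetric group.
The actions for distinct pairs $(p,D)$ are independent.
The case $D=0$ proves a conjecture of Cerbu, Gunther, Magee, and Peilen.
The main tool is a family of Galois symmetries that rotate the
coordinate fibers by Jacobi sums.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Fix a prime $p\ge5$ and an element $D\in\F_p\setminus\{4\}$.
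The surface
\[
X_D:\quad x^2+y^2+z^2-xyz=D
\]
carries the Vieta involutions
\[
s_x:x\mapsto yz-x,\qquad s_y:y\mapsto xz-y,\qquad s_z:z\mapsto xy-z,
\]
each of which leaves the other two coordinates unchanged.
They generate a group $\Gamma$. Let $H$ be generated by $\Gamma$ and
the coordinate permutations, and let $H^+\subset H$ be generated by
the rotations
\[
R_x(x,y,z)=(x,z,xz-y),\qquad R_y(x,y,z)=(xy-z,y,x).
\]
A point of $X_D(\F_p)$ is \emph{essential} if it equals
$(\tr A,\tr B,\tr AB)$ for some generating pair $A,B$ of
$\SL_2(\F_p)$. The essential points form the vertex set $S_D(p)$ of
the generalized Markoff graph, whose edges are given by $s_x,s_y,s_z$.
This set is empty exactly when
\begin{equation}\label{eq:empty}
(p,D)\in\{(5,1),(5,2),(7,2),(7,3),(11,3)\}.
\end{equation}
We call all other pairs $(p,D)$ \emph{admissible}.

The group $V\cong C_2^2$ of even sign changes acts freely on $S_D(p)$
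and commutes with $\Gamma$. Put
\[
\Omega_D(p)=S_D(p)/V,\qquad n=|\Omega_D(p)|.
\]
The permutation group $G_D(p)$ induced by $\Gamma$ on $S_D(p)$ lies in
the centralizer of $V$, which is a wreath product
\[
W_D(p)\cong V\wr\Sym(n).
\]
The commutator subgroup $W_D(p)'$ has index $8$ in $W_D(p)$.
Let $n_0$ and $n_1$ count the classes in $\Omega_D(p)$ with $x=0$ and
with $2z=xy$, respectively.

\begin{theorem}[Maximality of the Vieta group]\label{thm:main}
For every admissible pair $(p,D)$,
\[
W_D(p)'\subseteq G_D(p)\subseteq W_D(p).
\]
In particular, $\Gamma$ is transitive on $S_D(p)$ and induces the
alternating or symmetric group on $\Omega_D(p)$.
The index of $G_D(p)$ in $W_D(p)$ is $i_0i_1$, where
\[
i_0=\begin{cases}4,&2\mid n_0,\\1,&\text{otherwise},\end{cases}
\qquad
i_1=\begin{cases}2,&4\mid n-2n_0-n_1,\\1,&\text{otherwise}.\end{cases}
\]
\end{theorem}

Thus one word in the Vieta involutions carries any $n-2$ vertices in
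distinct sign classes to any other such list of vertices.
Here $n=p^2/4+O(p)$. One can also control several graphs at once.

\begin{theorem}[Independence]\label{thm:independence}
If $(p_1,D_1),\dots,(p_r,D_r)$ are distinct admissible pairs, then the
commutator subgroup of $\Gamma$ maps onto
$\prod_{j=1}^r W_{D_j}(p_j)'$. The primes $p_j$ need not be distinct.
\end{theorem}

\begin{corollary}\label{cor:consequences}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item Let $D\in\Z$, and let $M$ be squarefree and prime to $6(D-4)$.
Any two points of $X_D(\Z/M\Z)$ that are essential modulo every prime
factor of $M$ lie in the same $\Gamma$-orbit.
\item If $(p,D)$ is admissible, every subgroup of $\Gamma$ of index
less than $n$ is transitive on $S_D(p)$. This fails for index $n$.
\end{enumerate}
\end{corollary}

Transitivity was conjectured by Baragar \cite{Baragar91} for $D=0$ and,
for the group $H$, by McCullough and Wanderley \cite{MW13} in general.
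For $D=0$ it was obtained for large $p$ by Bourgain, Gamburd, and
Sarnak \cite{BGS26} together with Chen \cite{Chen24}, and recently for
all $p\ge5$ by Jabara \cite{Jabara26}, with computer assistance.
For general $D$, Martin \cite{Martin25} settled the primes with
$24\,504\,480\nmid p^2-1$. Kingsbury-Neuschotz \cite{KN26} and
Chen \cite{Chen26} together settled all large primes.
Jiang \cite[Theorem~1.1]{Jiang26} proved that $\Gamma$ is transitive
for every $D\ne4$ once $p>10^{320}$; a version with $10^{180}$ is
quoted in \cite{Jabara26}.
Theorem~\ref{thm:main} removes the threshold from Jiang's theorem and
replaces transitivity by the determination of the group.

The permutation group itself has been studied for $D=0$.
Cerbu, Gunther, Magee, and Peilen \cite{CGMP20} showed that $H$ acts on
$\Omega_0(p)$ by even permutations exactly when $p\equiv3\pmod{16}$,
and conjectured that its image always contains the alternating group.
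Meiri and Puder \cite{MP18} proved this for $p\equiv1\pmod4$ whenever
the action is transitive, and for a density-one set of primes
$p\equiv3\pmod4$. They deduced transitivity for suitable squarefree
moduli. Theorem~\ref{thm:main} proves the conjecture for every
$p\ge5$ and extends it to every $D\ne4$. It is a rank-two counterpart
of Gilman's theorem \cite{Gilman77} on generating $r$-tuples of
$\mathrm{PSL}_2(\F_p)$ with $r\ge3$.

We now describe the arithmetic tool. Put $N=p^2-1$ and
$K=\Q(\mu_N)$, and fix a prime $\mathfrak p$ of $K$ above $p$.
Reducing $\exp(2\pi iw)$ modulo $\mathfrak p$ gives an isomorphism
\[
\e:\tfrac1N\Z/\Z\longrightarrow\F_{p^2}^\times .
\]
Write $D-2=\e(v)+\e(-v)$, so that $v\ne0$.
For $a\in\F_p\setminus\{\pm2\}$, write
\[
a=\lambda+\lambda^{-1},\qquad \lambda^2=\e(u).
\]
On the fiber $C(a)=\{P\in X_D(\F_p):x(P)=a\}$ we use the coordinates
$\alpha,\beta$ defined by
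\begin{equation}\label{eq:coordinates}
y=\alpha+\beta,\qquad z=\lambda\alpha+\lambda^{-1}\beta .
\end{equation}
Call $a$ \emph{smooth} if $a^2\notin\{4,D\}$, that is, if
$u\ne0,\pm v$. Fix a generator $\gamma$ of $\F_{p^2}^\times$, and set
$\gamma_a=\gamma^{1+p}$ if $\lambda\in\F_p$ and
$\gamma_a=\gamma^{1-p}$ otherwise.
With $\{\cdot\}$ denoting the fractional part, put
\[
\epsilon(u,v)=\{u+v\}+\{u-v\}-2\{u\}.
\]

\begin{theorem}[Galois rotations]\label{thm:galois}
For each $k\in(\Z/N\Z)^\times$ there is a permutation $g_k$ of
$\bigsqcup_{D\ne4}X_D(\F_p)$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item It preserves $D$, the coordinate $x$, and the essential loci.
\item It normalizes the permutation groups induced by $H^+$ and by $V$.
\item For every $D$ and every smooth $a$, it acts on $C(a)$ by
\[
(\alpha,\beta)\longmapsto
\bigl(\gamma_a^{\epsilon(ku,kv)}\alpha,\
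\gamma_a^{-\epsilon(ku,kv)}\beta\bigr).
\]
\end{enumerate}
\end{theorem}

The exponents in (3) belong to $\{0,\pm1\}$. Hence $g_k$ either fixes
a smooth fiber pointwise or permutes it in a single cycle, however
small the order of $\lambda$ may be.
The permutations come from the Galois action at the cusps of the
modular curves attached to the orbits. Chen \cite{Chen26} uses the
same cusps, and the bad reduction of the associated three-point
covers, to bound orbit sizes from below. Our use of a $p$-cycle and of
the Guralnick--Magaard theorem follows Meiri and Puder.

The proof has an arithmetic part and a group-theoretic part.
Section~\ref{sec:prelim} collects the facts that we need about trace
triples. Section~\ref{sec:galois} proves Theorem~\ref{thm:galois} and
deduces transitivity of $H^+$. Section~\ref{sec:blocks} rules out
block systems and obtains the alternating group; one cited theorem
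there depends on the classification of finite simple groups.
Section~\ref{sec:proof} proves the main results.
Appendix~\ref{app:small} contains the checks for $p\le11$.

\section{Trace triples and rotations}\label{sec:prelim}

Under the Nielsen action on trace triples, $H$ is the image of
$\Out(F_2)$ and $H^+$ is the image of $\Out^+(F_2)\cong\SL_2(\Z)$.
The group $H^+$ contains the cyclic permutations of the coordinates,
and $H=H^+\langle s_z\rangle$. Also $\Gamma$ is normal in $H$, the
group $H/\Gamma$ is a quotient of $S_3$, and $R_x^2,R_y^2\in\Gamma$.
A triple is \emph{axial} if two of its coordinates vanish.
We write $\chi$ for the quadratic character of $\F_p$, and $\phi$ for
either root of $t^2-t-1$.

\begin{proposition}[Literature inputs]\label{prop:literature}
Let $p\ge5$ and $D\ne4$.
\begin{enumerate}[label=(\arabic*)]
\item Each point of $X_D(\F_p)$ comes from a pair in $\SL_2(\F_p)$.
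The pair is absolutely irreducible, is determined up to conjugation
over $\overline\F_p$, and has commutator trace $D-2$.
\item No axial point is essential. If a point is neither axial nor
essential, then either $D\in\{2,3\}$ and its coordinates lie in
$\{0,\pm1,\pm\sqrt2,\pm\phi,\pm(1-\phi)\}$, or $D=2+\phi$ for some
choice of $\phi$ and its coordinates lie in $\{0,\pm1,\pm\phi\}$.
\item Every $H^+$-orbit in $\Omega_D(p)$ has at least $p$ elements.
\item If $p\le101$, then $H$ has at most one orbit on $S_D(p)$.
\end{enumerate}
\end{proposition}

Part (1) is due to Macbeath \cite{Macbeath69}, and part (2) is in
\cite[\S~11]{MW13}; see also \cite[Theorem~2.5]{Martin25}.
Part (3) is \cite[Theorem~1.1]{Chen26}, in the form given in
\cite[Proposition~2.1]{Jiang26}. Part (4) is the computation reported
in \cite{MW13}. It is also contained in \cite[Theorem~1.1]{Martin25}.

We recall the standard description of the fibers \cite[\S~2]{BGS26}.
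For $a\ne\pm2$, the equation of $C(a)$ in the coordinates
\eqref{eq:coordinates} is
\[
\alpha\beta=\frac{a^2-D}{a^2-4}\ne1,
\]
and $R_x(\alpha,\beta)=(\lambda\alpha,\lambda^{-1}\beta)$.
If $\lambda\in\F_p$, we call $a$ \emph{split}, and then
$\alpha,\beta\in\F_p$. Otherwise $a$ is \emph{nonsplit}, and
$\beta=\alpha^p$. A smooth fiber is therefore a torsor under
$\langle\gamma_a\rangle$. This group has order $2L_-$ in the split
case and $2L_+$ in the nonsplit case, where
\[
L_-=\frac{p-1}2,\qquad L_+=\frac{p+1}2 .
\]

The fibers $C(\pm2)$ have equations $(y\mp z)^2=D-4$.
Suppose that $D-4=s^2$ with $s\in\F_p$. Then they consist of four
lines, which $V$ permutes simply transitively. All their points are
essential. Indeed, an irreducible subgroup of $\SL_2(\F_p)$ with an
element of order $p$ contains two subgroups of order $p$, and these
generate $\SL_2(\F_p)$. The classes of
\begin{equation}\label{eq:parabolic}
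(2,\,js,\,(j+1)s),\qquad j\in\F_p,
\end{equation}
thus form a cycle of $R_x$ in $\Omega_D(p)$.

Suppose instead that $\chi(D-4)=-1$. Then $C(\pm2)$ is empty.
A value with $a^2=D$ is nonsplit, so its fiber is one axial point.
Hence all coordinates of essential points are smooth. Summing over the
fibers gives
\begin{equation}\label{eq:count}
|X_D(\F_p)|=(p-1)^2-p\bigl(1+\chi(D)\bigr),
\qquad\text{so}\qquad n\le L_-^2 .
\end{equation}

In both cases, the cycle of $R_x$ through a class in $\Omega_D(p)$
with first coordinate $\pm a$ has length
\begin{equation}\label{eq:lengths}
p\ \text{ if }a=\pm2,\qquad
1\text{ or }2\ \text{ if }a=0,\qquad
\ord(u)\ge3\ \text{ otherwise}.
\end{equation}

Let $\|\cdot\|$ be the distance to the nearest integer.
For $u\ne0,\pm v$, the function $\epsilon(u,v)$ is odd in $u$ and even
in $v$. It equals $\pm1$ if $\|u\|<\|v\|$, and $0$ otherwise.
Call a smooth value $a$ \emph{regular} if $\epsilon(ku,kv)\ne0$ for
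some $k\in(\Z/N\Z)^\times$, and \emph{exceptional} otherwise.
The value $0$ is never regular. The next lemma is a small part of
Schwarz's list of finite hypergeometric groups, and we prove it
directly.

\begin{lemma}\label{lem:exceptional}
If $a$ is exceptional, then $\ord(u)\le5$, and equality forces $D=3$
or $D=2+\phi$ for some choice of $\phi$.
If $p>5$ and $\phi\in\F_p$, then $1-\phi$ is regular for $D=2+\phi$
and exceptional for $D=3$ and $D=3-\phi$.
\end{lemma}

\begin{proof}
Let $a$ be exceptional, and put $m=\ord(u)$ and $m'=\ord(v)\ge2$.
The algebraic integer $2\cos2\pi v-2\cos2\pi u$ is totally positive.
Its norm is at least $1$, so the mean of its conjugates is at least
$1$. In terms of the M\"obius and Euler functions, this says
\[
t(m')-t(m)\ge1,\qquad t(j)=2\mu(j)/\varphi(j).
\]
We have $t(6)=1$, $t(10)=1/2$, and $t(j)\le1/3$ for all other $j\ge2$.
If $m\ge6$, then $t(m)\ge-1/3$, so $m'=6$.
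But then $\|ku\|=1/m\le\|kv\|$ for some $k$, a contradiction.
If $m=5$, then $t(m)=-1/2$, so $m'\in\{6,10\}$.
These orders correspond to $D=3$ and $D=2+\phi$.

For $D=3$ and $a=1-\phi$ we have $\|ku\|\ge1/5>1/6=\|kv\|$.
For $D=2+\phi$, the values $\phi$ and $1-\phi$ have $u=\pm2v$ and
$u=\pm6v$. Testing $kv=1/10$ and $kv=3/10$ shows that the first is
exceptional and the second regular. Interchanging the two roots
handles $D=3-\phi$.
\end{proof}

\section{Galois rotations and orbit structure}\label{sec:galois}

\subsection{Two arithmetic inputs}

Let $\widehat F_2$ be the free profinite group on $\mathsf a,\mathsf b$.
Put $\mathsf a'=\mathsf b\mathsf a\mathsf b^{-1}$, and let $\Pi$ be the
closed subgroup generated by $\mathsf a$ and $\mathsf a'$.
Cutting a once-punctured torus along $\mathsf a$ identifies $\Pi$ with
the geometric fundamental group of
$U=\mathbb P^1\setminus\{0,1,\infty\}$. The elements $\mathsf a$ and
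$\mathsf a'^{-1}$ are loops around $0$ and $1$, and their product
$[\mathsf a,\mathsf b]$ generates an inertia group at $\infty$.
Write $\mathrm{cyc}$ for the cyclotomic character.

\begin{proposition}[The Tate curve]\label{prop:tate}
For each $\sigma\in\Gal(\overline\Q/\Q)$ there is an automorphism
$\Phi$ of $\widehat F_2$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $\Phi(\mathsf a)=\mathsf a^{\mathrm{cyc}(\sigma)}$, and
$\Phi(\mathsf b)=f\mathsf b$ for some $f\in\Pi$.
\item On $\Pi$, it is conjugation by a lift
$\tilde\sigma\in\pi_1(U_\Q)$ of $\sigma$.
\item Its outer class normalizes the closure of $\Out^+(F_2)$ in
$\Out(\widehat F_2)$.
\end{enumerate}
\end{proposition}

Here $\Phi$ represents the outer action of $\sigma$ on the fundamental
group of the punctured Tate curve. Parts (1) and (2) are read off from
Nakamura's formulas \cite[Theorem~3.4]{Nakamura99} after composing with
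an inner automorphism. They are a case of the degeneration theory of
\cite{IN97}. Part (3) holds because the action factors through the
arithmetic fundamental group of the moduli stack of elliptic curves,
in which the geometric fundamental group is normal.

For $w\in\frac1N\Z/\Z$ and a prime $\mathfrak l\nmid N$ of $K$, let
$\omega_w$ be the $(Nw)$th power of the $N$th power residue symbol at
$\mathfrak l$. If $w$, $w'$, and $w+w'$ are nonzero, put
\[
J_{w,w'}(\mathfrak l)=-\sum_{s\bmod\mathfrak l}
\omega_w(s)\,\omega_{w'}(1-s),
\]
and extend this multiplicatively to ideals prime to $N$.
Let $\sigma_j\in\Gal(K/\Q)$ raise roots of unity to the power $j$.
Weil's theorem \cite{Weil52} states that
\begin{equation}\label{eq:weil}
J_{w,w'}\bigl((\xi)\bigr)=
\prod_{j\in(\Z/N\Z)^\times}
\sigma_{-j}^{-1}(\xi)^{\{jw\}+\{jw'\}-\{j(w+w')\}}
\end{equation}
for every $\xi\in\mathcal O_K$ with $\xi\equiv1\pmod{N^2}$.

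\subsection{Construction of the rotations}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Let $\sigma\in\Gal(\overline\Q/K)$, and take $\Phi,f,\tilde\sigma$ as
in Proposition~\ref{prop:tate}. By
Proposition~\ref{prop:literature}(1), a point of $X_D(\F_p)$ is a
conjugacy class of representations
$\rho:\widehat F_2\to\SL_2(\F_p)$. The map $\rho\mapsto\rho\circ\Phi$
defines a permutation $\sigma^*$ of these points, which does not change
the image of $\rho$. Every eigenvalue of an element of $\SL_2(\F_p)$
has order dividing $N$, and $\mathrm{cyc}(\sigma)\equiv1\pmod N$.
So $\sigma^*$ preserves the traces of $\mathsf a$ and
$[\mathsf a,\mathsf b]$. It normalizes the image of $H^+$ by
Proposition~\ref{prop:tate}(3). It normalizes $V$, because $V$ acts by
twisting with the characters $\widehat F_2\to\{\pm1\}$.
Thus $\sigma^*$ has properties (1) and (2), and so does $R_x$.
We now compute $\sigma^*$ on a smooth fiber $C(a)$.

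\smallskip
\emph{Step 1: a hypergeometric sheaf.}
The point $(\alpha,\beta)$ is represented over $\F_{p^2}$ by
\[
\rho(\mathsf a)=A=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},
\qquad
\rho(\mathsf b)=B=\begin{pmatrix}\alpha&1\\ \alpha\beta-1&\beta\end{pmatrix}.
\]
No entry of $B$ vanishes, so $A$ and $A'=BAB^{-1}$ have no common
eigenvector. Hence
\[
\vartheta(\mathsf a)=\lambda A,\qquad \vartheta(\mathsf a')=\lambda A'
\]
defines an absolutely irreducible representation of $\Pi$.
Its local monodromies at $0,1,\infty$ have eigenvalues
\begin{equation}\label{eq:local}
(1,\e(u)),\qquad(1,\e(-u)),\qquad(\e(v),\e(-v)).
\end{equation}
These data determine $\vartheta$ up to conjugacy, since they give the
traces and determinants of two generators and the trace of their
product.

Let $\cL_w$ be the Kummer sheaf of $\F_{p^2}$-vector spaces on
$\mathbb G_{m,K}$ with monodromy $\e(w)$, extended by zero to
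$\mathbb A^1$. Let $\pi(s,t)=t$, and consider the sheaf
\[
\mathcal H=R^1\pi_!\bigl(
\cL_{v+u}(s)\otimes\cL_{v-u}(1-s)\otimes\cL_{-v}(t-s)\bigr)
\]
on $\mathbb A^1_K$. This is the sheaf attached to Euler's hypergeometric
integral. For $t\ne0,1$ the integrand is ramified at each of
$s=0,t,1,\infty$, so $\mathcal H$ is lisse of rank two on $U$.
If the integrand has monodromies $m_0,m_t,m_1$ at $s=0,t,1$, the
classical local eigenvalues of the integral at $t=0,1,\infty$ are
\[
(1,m_0m_t),\qquad(1,m_tm_1),\qquad
\bigl(m_t^{-1},(m_0m_tm_1)^{-1}\bigr).
\]
For $\mathcal H$ these are \eqref{eq:local}. Therefore $\mathcal H$
extends $\vartheta$ to a representation of $\pi_1(U_K)$.

The stalk $\mathcal H_0$ injects into the nearby stalks. To see this,
take a small closed disc containing $s=0$ and $s=t$. The kernel is a
quotient of $H^0$ of this disc with coefficients in the integrand, and
that group vanishes because we extended by zero.
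The same argument applies to $\mathcal H_1$.
The constant factor $\cL_{-v}(-1)$ is trivial, since $2\ord(v)\mid N$.
By base change,
\[
\begin{aligned}
\mathcal H_0&=H^1_c\bigl(U_{\overline\Q},\
\cL_u(s)\otimes\cL_{v-u}(1-s)\bigr),\\
\mathcal H_1&=H^1_c\bigl(U_{\overline\Q},\
\cL_{u+v}(s)\otimes\cL_{-u}(1-s)\bigr).
\end{aligned}
\]
Both are one-dimensional, so they are the inertia-invariant lines at
$0$ and $1$. Let $\psi_0,\psi_1$ be the characters of
$\Gal(\overline\Q/K)$ on these lines. By the trace formula, their values
at Frobenius elements away from $Np$ are the reductions of the Jacobi
sums $J_{u,v-u}$ and $J_{u+v,-u}$.
Other conventions for Frobenius or for the Kummer sheaves would negate
the exponent in \eqref{eq:ratio} below for all $u,v$ at once.
That change is absorbed by inverting $g_k$.

\smallskip
\emph{Step 2: the action on the fiber.}
By Proposition~\ref{prop:tate}, the elements $\tilde\sigma$ and
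$f^{-1}\tilde\sigma$ conjugate $\mathsf a$ and $\mathsf a'$,
respectively, to their $\mathrm{cyc}(\sigma)$th powers.
Inertia groups are self-normalizing in $\Pi$, so these elements lie in
the corresponding decomposition groups. Their images under $\vartheta$
commute with $A$ and $A'$, respectively. The invariant line of
$\lambda A$ is the second coordinate axis. Hence
\[
\vartheta(\tilde\sigma)=\diag(*,\psi_0(\sigma)),\qquad
\vartheta(f^{-1}\tilde\sigma)=B\diag(*,\psi_1(\sigma))B^{-1},
\]
and so
\[
\vartheta(f)B=\diag(*,\psi_0(\sigma))\,B\,\diag(*,\psi_1(\sigma))^{-1}.
\]
Let the integer $i$ represent the image of $f$ under the homomorphism
$\Pi\to\Z/N\Z$ that sends $\mathsf a$ and $\mathsf a'$ to $1$.
Then $\vartheta(f)=\lambda^i\rho(f)$, and $i$ does not depend on the
point or on $D$. The image of our point under $\sigma^*$ is represented
by $(A,\rho(f)B)$, and its coordinate $\beta$ is the lower right entry
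of $\rho(f)B$. Consequently $R_x^{-i}\sigma^*$ multiplies $\beta$ by
$\psi_0(\sigma)/\psi_1(\sigma)$. It preserves the product $\alpha\beta$.

\smallskip
\emph{Step 3: the choice of $\sigma$.}
By the Chinese remainder theorem, choose $\xi\equiv1\pmod{N^2}$ such
that $\sigma_{-k}^{-1}(\xi)\equiv\gamma\pmod{\mathfrak p}$ and
$\xi\equiv1$ at every prime above $p$ other than
$\sigma_{-k}\mathfrak p$. Let $\sigma$ be a product of Frobenius
elements following the factorization of $(\xi)$.
This choice does not depend on $u$ or $v$.
Modulo $\mathfrak p$, only $j=k$ and $j=kp$ contribute to
\eqref{eq:weil}, with bases $\gamma$ and $\gamma^p$. Since
\[
\bigl(\{u+v\}+\{-u\}\bigr)-\bigl(\{u\}+\{v-u\}\bigr)=\epsilon(u,v),
\]
we obtain
\begin{equation}\label{eq:ratio}
\psi_1(\sigma)/\psi_0(\sigma)
=\gamma^{\epsilon(ku,kv)+p\,\epsilon(kpu,kpv)}.
\end{equation}
Now $pv=\pm v$, while $pu=u$ for split $a$ and $pu=-u$ for nonsplit $a$.
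The right side of \eqref{eq:ratio} is therefore
$\gamma_a^{\epsilon(ku,kv)}$. We take $g_k=R_x^{-i}\sigma^*$.
\end{proof}

\subsection{Transitivity}

The permutations $g_k$ carry orbits to orbits. The following lemma
shows that they fix each orbit. Its proof is a form of Martin's
polynomial reduction \cite{Martin25}.

\begin{lemma}\label{lem:marginal}
Let $O,O'\subseteq X_D(\F_p)$ be $H^+$-invariant.
If $|O\cap C(a)|=|O'\cap C(a)|$ for all $a\in\F_p$, then $O=O'$.
\end{lemma}

\begin{proof}
For $F\in\F_p[x,y,z]$ put $\Lambda(F)=\sum_OF-\sum_{O'}F$.
This functional is $H^+$-invariant and vanishes on $\F_p[x]$, hence
also on $\F_p[y]$ and $\F_p[z]$. We show by induction on the total
degree that it vanishes on every monomial.

The equation of $X_D$ lowers the degree of any monomial divisible by
$xyz$. After a cyclic permutation, it remains to treat $x^iy^j$ with
$i,j\ge1$. If $i\ge j$, then
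\[
(x^{i-j}y^j)\circ R_x^{-1}=x^{i-j}(xy-z)^j
=x^iy^j+\text{terms of lower degree}.
\]
Since $x^{i-j}y^j$ also has lower degree, $\Lambda(x^iy^j)=0$.
If $i<j$, use $(x^iy^{j-i})\circ R_y$ instead.
Thus $\Lambda=0$. The indicator function of each point is a
polynomial, so $O=O'$.
\end{proof}

\begin{proposition}\label{prop:transitive}
For every admissible pair, $H^+$ is transitive on $S_D(p)$.
\end{proposition}

\begin{proof}
The maps $s_z$ and $g_k$ normalize the image of $H^+$ and preserve $x$.
By Lemma~\ref{lem:marginal}, they preserve every $H^+$-orbit.
In particular $H$ and $H^+$ have the same orbits, and
Proposition~\ref{prop:literature}(4) lets us assume $p\ge103$.

Let $O\subseteq S_D(p)$ be an orbit. By Theorem~\ref{thm:galois}, it
contains every regular fiber that it meets. By cyclic symmetry, the
same holds for the fibers of $y$ and $z$.
Lemma~\ref{lem:exceptional} shows that the values which are not
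regular have at most seven distinct squares: $4$, $D$, and five with
$2\le\ord(u)\le5$. At most two sign classes share a given pair
$(x^2,y^2)$. If no coordinate occurring in $O$ were regular, the image
of $O$ in $\Omega_D(p)$ would have at most $98$ elements, contrary to
Proposition~\ref{prop:literature}(3).
So $O$ contains a regular fiber. On that fiber $y^2$ takes at least
$(p-1)/4$ values. The set
\[
\mathcal X(O)=\{a^2-4:\ a\text{ is a regular coordinate of a point of }O\}
\subseteq\F_p^\times
\]
therefore has at least $(p-1)/4-7>\sqrt p$ elements.

Suppose that $O'$ is a second orbit, and put
$\mathcal X=\mathcal X(O)$ and $\mathcal Y=\mathcal X(O')$.
An $x$-fiber contained in $O$ cannot meet a $y$-fiber contained in $O'$.
The discriminant of the equation of $X_D$ with respect to $z$ is
$(x^2-4)(y^2-4)+4(D-4)$. Hence $\chi(XY+4(D-4))=-1$ for all
$X\in\mathcal X$ and $Y\in\mathcal Y$. Taking $t=4(D-4)/X$, we find
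\[
|\mathcal X|\,|\mathcal Y|^2
\le\sum_{t\in\F_p}\Bigl|\sum_{Y\in\mathcal Y}\chi(Y+t)\Bigr|^2
=p|\mathcal Y|-|\mathcal Y|^2 .
\]
This gives $|\mathcal X|\,|\mathcal Y|<p$, a contradiction.
\end{proof}

\section{Block systems and the alternating group}\label{sec:blocks}

Throughout this section $(p,D)$ is admissible and $\Omega=\Omega_D(p)$.
By Proposition~\ref{prop:transitive}, a nonempty subset of $\Omega$
that is stable under $R_x$ and $R_y$ is all of $\Omega$.

\begin{proposition}[Primitive groups]\label{prop:primitive-groups}
Let $G$ be a primitive permutation group of degree $n$.
\begin{enumerate}[label=(\arabic*)]
\item If $G$ contains a cycle of prime length at most $n-3$, then
$G\supseteq\Alt(n)$.
\item If an element of $G$ of order greater than $2$ fixes more than
$n/2$ points, then
\[
\Alt(m)^r\subseteq G\subseteq\Sym(m)\wr\Sym(r)
\]
for some $m\ge5$ and $r\ge1$. The action is the product action on
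$\Delta^r$, where $\Delta$ is the set of $\ell$-subsets of
$\{1,\dots,m\}$ and $1\le\ell\le m/2$.
\end{enumerate}
\end{proposition}

Part (1) is Jordan's theorem \cite[Theorem~13.9]{Wielandt64}.
Part (2) is contained in the theorem of Guralnick and Magaard
\cite[Theorem~1]{GM98}. In the other cases on their list, the element
in question is an involution; see also \cite[\S~4]{MP18}.

\subsection{Surfaces with parabolic points}

\begin{proposition}\label{prop:square}
If $\chi(D-4)=1$, the image of $H^+$ contains $\Alt(\Omega)$.
\end{proposition}

\begin{proof}
By \eqref{eq:parabolic} and \eqref{eq:lengths}, $R_x^N$ and $R_y^N$
act on $\Omega$ as $p$-cycles. Their supports are
$Z_x=\{x=\pm2\}$ and $Z_y=\{y=\pm2\}$, which meet in one or two
classes. Consider a system of blocks of size at least $2$.
A $p$-cycle preserves every block, since otherwise it would move at
least $2p$ points. A block meeting $Z_x\cap Z_y$ therefore contains
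$Z_x\cup Z_y$. It is then stable under $R_x$ and $R_y$, so it is
$\Omega$. Thus the action is primitive. Since
$n\ge2p-2\ge p+3$, Proposition~\ref{prop:primitive-groups}(1) applies.
\end{proof}

\subsection{Rows and columns}

For the rest of this section assume that $\chi(D-4)=-1$ and $p\ge11$.
The only admissible pair not yet covered is $(7,0)$, which is treated
in Appendix~\ref{app:small}.

A \emph{row} is a nonempty level set of $x^2$ in $\Omega$, and a
\emph{column} is a nonempty level set of $y^2$. A row and a column
share at most two classes. Each row is labeled by $\pm u$, and is
either regular or exceptional.

Let $\cT$ be the group generated by $R_x$ and the $g_k$, acting on the
union of all the sets $\Omega_D(p)$ with $\chi(D-4)=-1$.
It is abelian by Theorem~\ref{thm:galois}(3).
Every $g_k$ is trivial on the exceptional rows.
A regular fiber is a single cycle of some $g_k$, so it is contained in
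$S_D(p)$ as soon as it meets $S_D(p)$. A regular row therefore has
length $L=L_-$ or $L=L_+$, according as it is split or nonsplit.
Its classes are parametrized by $\alpha^2$. The group $\cT$ multiplies
$\alpha^2$ by the surjective character $\theta:\cT\to\mu_L$ given by
\[
\theta(R_x)=\e(u),\qquad\theta(g_k)=\gamma_a^{2\epsilon(ku,kv)}.
\]

\begin{lemma}\label{lem:rows-exist}
For each sign, $\Omega$ has a regular row with $\ord(u)=L_\pm$.
\end{lemma}

\begin{proof}
For $p=11$ see Appendix~\ref{app:small}. Let $p\ge13$.
Every split value is smooth, because $\chi(D-4)=-1$.
Since $L_+\ge7$, there are at least four elements $u$ of order $L_+$,
and we may choose one with $u\ne\pm v$.
In both cases $\ord(u)\ge6$. So the value is regular by
Lemma~\ref{lem:exceptional}, and its fiber is essential by
Proposition~\ref{prop:literature}(2).
\end{proof}

\begin{lemma}[Separation of rows]\label{lem:separation}
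Consider two regular rows of the same length $L$, possibly for
different values of $D$, with data $(u,v,\theta)$ and $(u',v',\theta')$.
Let $L=dh$ with $d>1$. If $\theta^h$ and $\theta'^h$ have the same
kernel, then $hu'=\pm hu$.
\end{lemma}

\begin{proof}
We have $\theta'^h=\theta^{hj}$ for some $j$ prime to $d$.
The two rows have the same $\gamma_a$, and $\gamma_a^{2h}$ has order $d$.
Choose $k$ with $\epsilon(ku,kv)=\pm1$. Evaluation at $g_k$ gives
\[
\pm j\equiv\epsilon(ku',kv')\pmod d .
\]
The right side is $0$ or $\pm1$, so $j\equiv\pm1\pmod d$.
Now evaluate at $R_x$.
\end{proof}

Let $\mathcal A\subseteq\Sym(\Omega)$ be generated by $H^+$ and the $g_k$.
For a block $\mathcal B$ of $\mathcal A$, let $d(\mathcal B)$ be the
index in $\cT$ of the stabilizer of $\mathcal B$.
This stabilizer contains the stabilizer of each point of $\mathcal B$.
Hence $d(\mathcal B)$ divides the length of every $\cT$-orbit that
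meets $\mathcal B$, and $\mathcal B$ contains exactly the fraction
$1/d(\mathcal B)$ of such an orbit.

\begin{lemma}\label{lem:block}
Suppose that a block $\mathcal B$ meets a regular row of length $L$,
and that $d=d(\mathcal B)>1$. Put $h=L/d$, and let $r$ be the number of
rows meeting $\mathcal B$. Then
\[
|\mathcal B|=rh,\qquad r\le h,\qquad r\le L/3 .
\]
\end{lemma}

\begin{proof}
If $\mathcal B$ met an exceptional row, every $g_k$ would preserve it.
It would then contain the given regular row, and $d$ would be $1$.
Since $L_-$ and $L_+$ are coprime, $\mathcal B$ cannot meet regular rows
of both lengths. So all $r$ rows are regular of length $L$, and
$|\mathcal B|=rh$.

For each of these rows, the stabilizer of $\mathcal B$ is the unique
subgroup of index $d$ containing $\ker\theta$, namely $\ker\theta^h$.
By Lemma~\ref{lem:separation}, each row has a label $u'$ with $hu'=hu$,
where $u$ labels the given row. This equation has $h$ solutions, so
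$r\le h$. That proves the last inequality when $d\ge3$.
If $d=2$, then $hu=-hu$. Each regular row then accounts for two distinct
solutions $\pm u'$, and $r\le h/2=L/4$.
\end{proof}

\begin{proposition}[Primitivity]\label{prop:primitive}
The group $\mathcal A$ is primitive on $\Omega$.
\end{proposition}

\begin{proof}
Take a system of blocks of size greater than $1$.
We first show that some block contains a regular row.
Suppose not. Then Lemma~\ref{lem:block} applies to blocks meeting the
two rows of Lemma~\ref{lem:rows-exist}. All blocks have the same size,
so
\[
r_-h_-=r_+h_+,\qquad r_\pm\le h_\pm,\qquad h_\pm\mid L_\pm .
\]
As $h_-$ and $h_+$ are coprime, $h_-\mid r_+$ and $h_+\mid r_-$. Thus
\[
h_-\le r_+\le h_+\le r_-\le h_- .
\]
All four numbers are equal, hence equal to $1$. This contradicts the
assumption on the block size.

Let $\mathcal B$ contain a regular row, of length $L\ge5$.
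Then $\mathcal B$ is stable under $R_x$, and it meets at least $L/2$
columns. Conjugating $\cT$ by a cyclic permutation of the coordinates
gives the corresponding group for columns. Let $d'$ be the index of
the stabilizer of $\mathcal B$ in that group, and suppose $d'>1$.

If $\mathcal B$ meets a regular column, Lemma~\ref{lem:block} gives
$L/2\le(L+1)/3$, which is false. So $\mathcal B$ meets at least three
columns, all exceptional. By Lemma~\ref{lem:exceptional} and
\eqref{eq:lengths}, there are at most five exceptional columns, and the
orbit lengths in them are, respectively,
\[
1\text{ or }2,\qquad3,\qquad4,\qquad5,\qquad5 .
\]
No $d'>1$ divides orbit lengths from three of these columns.
Hence $d'=1$. Then $\mathcal B$ is also stable under $R_y$, and
$\mathcal B=\Omega$.
\end{proof}

\subsection{Identification of the group}

\begin{proposition}\label{prop:nonsquare}
If $\chi(D-4)=-1$ and $p\ge11$, the image of $H^+$ contains
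$\Alt(\Omega)$.
\end{proposition}

\begin{proof}
For each sign, take a $g_k$ that moves a row of length $L_\pm$, and let
$g^\pm$ be its $L_\mp$th power. Then $g^\pm\ne1$, and its nontrivial
cycles are regular rows of length $L_\pm$.
The supports of $g^+$ and $g^-$ are disjoint. They cannot both have
size $n/2$, since $L_-L_+>n$ by \eqref{eq:count}.
So one of the two elements, say $g$, fixes more than $n/2$ points.
Its order is at least $5$, so
Proposition~\ref{prop:primitive-groups}(2) applies to $\mathcal A$.
We show that $r=\ell=1$.

Suppose $r\ge2$. An element that permutes the factors of $\Delta^r$
nontrivially fixes at most $n/|\Delta|$ points. So $g$ acts factor by
factor, with a fixed point in each factor. In a factor where it is
nontrivial, it therefore has both a fixed point and a cycle of length
at least $L_-$. Then $n\ge|\Delta|^2>L_-^2$, contrary to
\eqref{eq:count}.

Suppose $r=1$ and $\ell\ge2$. View $g^\pm$ in $\Sym(m)$, and choose a
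letter $i_\pm$ moved by $g^\pm$. Since $2\le\ell\le m-2$, some
$\ell$-subset contains exactly one element of each of the two pairs
$\{i_\pm,g^\pm i_\pm\}$. This subset is moved by both $g^+$ and $g^-$,
although their supports in $\Omega$ are disjoint.

Thus $\mathcal A\supseteq\Alt(\Omega)$. By
Theorem~\ref{thm:galois}(2), the image of $H^+$ is a nontrivial normal
subgroup of $\mathcal A$. So it contains $\Alt(\Omega)$ as well.
\end{proof}

\section{Proof of maximality and independence}\label{sec:proof}

Propositions~\ref{prop:square} and~\ref{prop:nonsquare}, together with
Appendix~\ref{app:small}, show that the image of $H^+$ contains
$\Alt(\Omega)$ for every admissible pair. In all cases $n\ge7$.
Indeed, $n\ge2p-2$ if $\chi(D-4)=1$, and $n\ge L_-+L_+=p\ge7$ otherwise.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $G=G_D(p)$ and $W=W_D(p)$. Since $H/\Gamma$ is solvable, the
image of $\Gamma$ in $\Sym(\Omega)$ also contains $\Alt(\Omega)$.
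The kernel of $W\to\Sym(\Omega)$ is the group $V^\Omega$ of functions
$\Omega\to V$. Let $V_0^\Omega$ consist of the functions whose values
have product $1$. Then
\[
W/V_0^\Omega\cong V\times\Sym(\Omega),\qquad
W'=V_0^\Omega\rtimes\Alt(\Omega).
\]
For the inclusion $W'\subseteq G$, it is therefore enough to prove
$V_0^\Omega\subseteq G$.

Let $\nu_x\in V$ change the signs of $y$ and $z$, and define
$\nu_y,\nu_z$ similarly. The integer $M=pL_-L_+$ is even, so
$R_x^M\in\Gamma$. This element is trivial on $C(\pm2)$, and it
multiplies $(y,z)$ by $\lambda^M=\pm1$ on every other fiber.
So it is a function $\Omega\to\{1,\nu_x\}$.
Its value is $\nu_x$ when $\ord(u)$ is the even member of
$\{L_-,L_+\}$, and $1$ when $\ord(u)$ is the odd member.
Both orders occur in $\Omega$. If $\chi(D-4)=1$, this holds because
every element of $\F_p$ is a coordinate in \eqref{eq:parabolic}.
Otherwise it follows from Lemma~\ref{lem:rows-exist} and
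Appendix~\ref{app:small}.

Choose three classes on which this function is not constant, and an
element of $G$ that induces a $3$-cycle on them and fixes all other
classes. Its commutator with $R_x^M$ equals $\nu_x$ on exactly two
classes and $1$ elsewhere. By conjugation, $G$ contains such an element
for every pair of classes. The same holds for $\nu_y$, and these
elements generate $V_0^\Omega$.

It remains to find the image of $G$ in $W/W'\cong V\times\{\pm1\}$.
The involution $s_z$ fixes three disjoint families of classes.
It acts trivially on the $n_1$ classes with $2z=xy$, as $\nu_x$ on the
$n_0$ classes with $y=0$, and as $\nu_y$ on the $n_0$ classes with $x=0$.
It exchanges the remaining classes in pairs, and each pair contributes
trivially to the factor $V$. So $s_z$ maps to
\[
(\nu_z^{n_0},\varsigma),\qquad\varsigma=(-1)^{(n-2n_0-n_1)/2},
\]
and similarly for $s_x$ and $s_y$. The three images generate
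$V\times\langle\varsigma\rangle$ if $n_0$ is odd, and
$1\times\langle\varsigma\rangle$ if $n_0$ is even.
This gives the stated index.
\end{proof}

For independence we must show that the permutation action determines
the surface.

\begin{lemma}\label{lem:rigidity}
Let $(p,D)$ and $(p',D')$ be admissible. If there is an $H$-equivariant
bijection $\iota:\Omega_D(p)\to\Omega_{D'}(p')$, then $(p,D)=(p',D')$.
\end{lemma}

\begin{proof}
If $\chi(D-4)=1$, the longest cycle of $R_x$ has length $p$, and no
cycle has length $p-1$. If $\chi(D-4)=-1$, the longest cycle has length
$L_+$, and the length $L_+-1$ also occurs.
So $p=p'$ and $\chi(D-4)=\chi(D'-4)$.

Suppose $D-4=s^2$. The cycle \eqref{eq:parabolic} is the unique
$p$-cycle of $R_x$, which acts on it by $j\mapsto j+1$.
By \eqref{eq:lengths}, the cycle of $R_y$ through the $j$th class has
length at most $2$ exactly when $j=0$. It has length $p$ exactly when
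$j=\pm2/s$. Thus the action determines $s^2$, and $D=D'$.

Now let $\chi(D-4)=-1$, and suppose $D\ne D'$. Then $p\ge11$.
The alternating group has trivial centralizer, so $\iota$ is the only
$H^+$-equivariant bijection between the two sets.
By Theorem~\ref{thm:galois}(2), it therefore commutes with every $g_k$.
Hence it maps regular rows onto regular rows, and exceptional classes
to exceptional classes. Lemma~\ref{lem:separation} with $h=1$ shows that
it preserves $x^2$ on regular rows. By \eqref{eq:lengths}, it preserves
$\ord(u)$ everywhere, and this determines $x^2$ when $\ord(u)\le4$.

Suppose that there were an exceptional class with $\ord(u)=5$.
By Lemma~\ref{lem:exceptional}, we could then arrange that $D=2+\phi$
and $D'\in\{3,3-\phi\}$. The value $1-\phi$ is regular for $D$, and its
fiber is essential by Proposition~\ref{prop:literature}(2).
But this value is exceptional for $D'$, a contradiction.

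So $\iota$ preserves $x^2$. By equivariance, it also preserves $y^2$,
$z^2$, and $(xy-z)^2$. The identity
\[
2(x^2+y^2-D)=x^2y^2-z^2-(xy-z)^2
\]
on $X_D$ now gives $D=D'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
Write $W_j'=W_{D_j}(p_j)'$ and $\Omega_j=\Omega_{D_j}(p_j)$.
Each $W_j'$ is perfect. Its simple quotients are therefore nonabelian,
and $V_0^{\Omega_j}$ is its only maximal normal subgroup.
By Theorem~\ref{thm:main}, the commutator subgroup $\Gamma'$ maps onto
each $W_j'$.

Suppose that $\Gamma'$ does not map onto $W_i'\times W_j'$ for some
$i\ne j$. Goursat's lemma gives an isomorphism
$\Alt(\Omega_i)\to\Alt(\Omega_j)$ compatible with the maps from
$\Gamma'$. Since the degrees are at least $7$, it is induced by a
$\Gamma'$-equivariant bijection $\Omega_i\to\Omega_j$, and this
bijection is unique. As $\Gamma'$ is normal in $H$, uniqueness makes it
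$H$-equivariant. This contradicts Lemma~\ref{lem:rigidity}.

Now fix $i$. For every $j\ne i$, the kernel of $\Gamma'\to W_j'$ maps
onto $W_i'$. Since $W_i'$ is perfect, so does the iterated commutator
of these kernels. That subgroup is trivial in all the other factors.
Hence the image of $\Gamma'$ contains each factor $W_i'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
Part (1) follows from Theorem~\ref{thm:independence} and the Chinese
remainder theorem. For part (2), every nontrivial quotient of $W_D(p)'$
maps onto $\Alt(n)$, whose order exceeds $(n-1)!$.
So $W_D(p)'$ has no proper subgroup of index less than $n$.
The image of a subgroup of $\Gamma$ of index less than $n$ therefore
contains $W_D(p)'$, which is transitive.
The stabilizer of a sign class has index $n$ and is intransitive.
\end{proof}

\appendix

\section{Verifications for small primes}\label{app:small}

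We consider the pairs with $p\le11$ and $\chi(D-4)=-1$. They are
\[
p=5:\ D=1,2;\qquad p=7:\ D=0,2,3;\qquad p=11:\ D=0,1,3,6,10 .
\]

For the five pairs in \eqref{eq:empty}, formula \eqref{eq:count} gives
$6$, $16$, $22$, $36$, and $78$ points, respectively.
All of them are nonessential by the list in \cite[\S~11]{MW13}.
There are six axial points when $\chi(D)=1$.
The tetrahedral orbit of $(1,1,1)$ has $16$ points on $X_2$.
The octahedral orbit of $(1,0,\sqrt2)$ has $36$ points on $X_3(\F_7)$.
The icosahedral orbit of $(\phi,1,1)$ has $72$ points on $X_3(\F_{11})$.

For $(p,D)=(7,0)$, the $28$ nonzero points are essential, so $n=7$.
The rows $x^2=1$ and $x^2=2$ have $\ord(u)=3=L_-$ and $\ord(u)=4=L_+$,
and each is one cycle of $R_x$. Thus $R_x^4$ is a $3$-cycle.
A transitive group of prime degree is primitive, so
Proposition~\ref{prop:primitive-groups}(1) shows that the image of
$H^+$ contains $\Alt(7)$.

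Finally we check Lemma~\ref{lem:rows-exist} for $p=11$ and $D\ne3$.
The value with $a^2=3$ is smooth and has $\ord(u)=6=L_+$.
It is therefore regular, and its fiber is essential.
The roots of $t^2-t-1$ are $4$ and $8$, and both have $\ord(u)=5=L_-$.
For $D=0,1$, either root is regular with an essential fiber, by
Lemma~\ref{lem:exceptional} and Proposition~\ref{prop:literature}(2).
For $D=6,10$, write $D=2+\phi$. The same two results then apply to
$a=1-\phi$.

\end{document}
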